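\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Generic junctions of segregated harmonic maps in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
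We study the free interface of energy minimizing maps from a domain in $\R^n$ into a finite union of half-lines, the basic model for optimal partitions and strongly competing species. For special boundary data, arbitrarily many phases can meet along a set of codimension two. We show that for generic boundary data the combinatorial form of Plateau's laws holds in every dimension. Outside a set of dimension at most $n-4$, the interface consists of smooth walls, smooth triple junctions, and a set of dimension at most $n-3$ on which the blow-up is unique and has four chambers, six walls and four triple junctions. Both bounds are sharp.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

In \cite{GS92}, Gromov and Schoen developed a regularity theory for energy minimizing maps into singular spaces of non-positive curvature. The simplest such space is the star
\[
\Sigma:=\{X\in\R^N: X_i\ge0,\ X_iX_l=0\text{ for }i\ne l\},\qquad d(X,Y):=\sum_i|X_i-Y_i|,
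\]
with $N\ge2$. Minimizers $u:\Omega\subset\R^n\to\Sigma$ of
\begin{equation}\label{e:energy}
\int_\Omega|\nabla u|^2dx=\sum_{i=1}^N\int_\Omega|\nabla u_i|^2dx
\end{equation}
describe segregated densities, and they are the local models for spectral optimal partitions \cite{CTV05,CL07,CL08}. See \cite{OVsurvey} for a survey. The sets $\{u_i>0\}$ are the \textit{phases}, and $\F(u):=\{u=0\}$ is the \textit{free interface}. Writing $\lambda(x)$ for the Almgren frequency at $x\in\F(u)$, we set
\[
\mathcal W:=\{\lambda=1\},\qquad \mathcal Y:=\{\lambda=3/2\},\qquad \sing(u):=\F(u)\setminus\mathcal W.
\]
The following is known.

\begin{theorem}\label{t:known}
Let $u\not\equiv0$ minimize \eqref{e:energy} in a connected open subset of $\R^n$.
\begin{itemize}
\item[i.] (\cite{GS92,CL08,TT12}) The set $\mathcal W$ of walls is relatively open in $\F(u)$. Near each of its points exactly two components $u_i,u_l$ are non-zero, and $u_i-u_l$ is harmonic with non-vanishing gradient.
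\item[ii.] (\cite{ST15}) $\lambda\ge3/2$ on $\sing(u)$.
\item[iii.] (\cite{Alper}, see also \cite{Dees}) $\sing(u)$ is $(n-2)$-rectifiable and has locally finite $\mathcal H^{n-2}$-measure.
\item[iv.] (\cite{OV}) $\mathcal Y$ is relatively open in $\sing(u)$. It is a $C^{1,\alpha}$ manifold of dimension $n-2$, along which three walls meet at $120^\circ$.
\end{itemize}
\end{theorem}

These results resemble the theory of soap films, where walls meet only in threes and triple junctions meet only in fours \cite{Taylor}. For minimizers of \eqref{e:energy}, however, both laws can fail. For every $j$, the function $|\mathrm{Re}(x_1+ix_2)^{j/2}|$ gives a minimizer in which $j$ phases meet in codimension two. More generally, the nodal set of every harmonic function is a free interface. One is therefore led to ask whether Plateau's laws hold for \textit{generic} minimizers, in the spirit of generic regularity for the obstacle problem \cite{FRS}.

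The earlier work on this question that we know of is in low dimensions. Generic planar configurations were studied by Lanzara, Montefusco, Nesi and Spadaro \cite{LMNS}. The closest work to ours is \cite{MS}, which treats generic regularity in dimension three for $\mathbb Z/2$ harmonic one-forms given by harmonic maps to trees, including the structure near tetrahedral points. For regularity near $T$-junctions, see also \cite{Tjunction}. We are concerned with $n\ge4$. There the junctions of codimension three are no longer isolated, and a priori they form a very irregular set.

\subsection{Main results}

Let $\Omega\subset\R^n$ be a bounded, connected Lipschitz domain, and let $g:\partial\Omega\to\Sigma$ be Lipschitz with $g\not\equiv0$. Let $X$ be a separable Banach space which embeds continuously in $\mathrm{Lip}(\partial\Omega)$ and is dense in $C(\partial\Omega)$. If $\Omega$ is smooth, one may take $X=C^k(\partial\Omega)$ for any $k\ge1$. For $h\in X$, let $u_h$ be the unique minimizer with boundary values $e^hg$.

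\begin{definition}
A closed set $Z\subset X$ is \textit{thin} if there is a finite-dimensional subspace $E\subset X$ such that $Z\cap(h+E)$ is Lebesgue null in $h+E$ for every $h\in X$. A property holds for \textit{generic} $h$ if it holds outside a countable union of thin sets. It then holds on a set which is both residual and prevalent.
\end{definition}

A \textit{cone} is a minimizer $U$ on $\R^n$ which is homogeneous of positive degree and has $\norm{U}_{L^2(\Sp^{n-1})}=1$. Its \textit{chambers} are the components of $\{U\ne0\}$. We call $U$ a \textit{quadruple cone} if, after a rotation, it depends on only three variables and its zero set in $\Sp^2$ is a connected graph with four trivalent vertices, six edges and four faces.

\begin{theorem}\label{t:main}
Let $n\ge4$. For generic $h\in X$ there is a decomposition
\[
\F(u_h)=\mathcal W\cup\mathcal Y\cup\mathcal Q\cup\mathcal E,\qquad \dim_{\mathcal H}\mathcal Q\le n-3,\qquad\dim_{\mathcal H}\mathcal E\le n-4,
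\]
such that at every point of $\mathcal Q$ the blow-up of $u_h$ is unique and is a quadruple cone.
\end{theorem}

In particular, the part of the interface not described by Theorem \ref{t:known}(i) and (iv) generically has codimension three instead of two. We also obtain a version of Gibbs' phase rule.

\begin{corollary}\label{c:gibbs}
For generic $h\in X$ and $2\le j\le5$, the set of points of $\Omega$ which lie in the closures of at least $j$ phases has dimension at most $n+1-j$.
\end{corollary}

All of these bounds are attained on open sets of data; see Remark \ref{r:sharp}. They come from a statement which is valid in every codimension. The \textit{index} $\ind(U)$ of a cone counts its homogeneous Jacobi fields of degree lower than that of $U$ (Definition \ref{d:index}). A cone with $f$ chambers has index at least $f-1$.

\begin{theorem}\label{t:index}
For generic $h\in X$ and every $m\ge1$, the set of points of $\F(u_h)$ at which the blow-up is unique and has index at least $m$ has dimension at most $n-m$. It is empty if $m>n$.
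\end{theorem}

\begin{remark}
We do not classify quadruple cones. In particular, we do not show that their zero set is the cone over the edges of a regular tetrahedron. In codimension greater than four, our results apply only to points with a unique blow-up. The proof of Theorem \ref{t:main} also works for $n=3$, where it gives $\mathcal E=\emptyset$.
\end{remark}

\subsection{Strategy and Organization}

Each Jacobi field of low degree imposes one condition on the pair $(h,x)$, and moving $x$ can satisfy only $n$ conditions. Counting growth rates of Jacobi fields in this way is familiar from work on isolated singularities of minimal hypersurfaces, see \cite{LiWang}. The count requires the solution to stay near one cone at all small scales, and most of the paper is spent on proving this outside a set of dimension $n-4$.

We follow the scheme of Simon \cite{Simon83,Simon95}, which combines three-annulus lemmas with a {\L}ojasiewicz inequality for cross-sections. The key point is in Section \ref{s:unique}. While the failure of translation invariance changes at a geometric rate, it is summable over scales. The approximating cone therefore cannot move, and so the geometric rate persists. No lower bound on the density of the singular set is needed.

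Section \ref{s:prelim} sets up the linear theory, and Section \ref{s:cones} treats three-dimensional cones of index at most three. In Section \ref{s:loj}, we prove the {\L}ojasiewicz inequality, using o-minimality in the manner of Kurdyka \cite{Kurdyka}. Section \ref{s:unique} deals with uniqueness of blow-ups. Theorems \ref{t:index} and \ref{t:main} are proved in Sections \ref{s:index} and \ref{s:main}.

\section{Preliminaries}\label{s:prelim}

Here we collect standard facts and describe the linearized problem. Throughout, $n\ge3$,
\[
\hat u_i:=u_i-\sum_{l\ne i}u_l,\qquad\text{and}\qquad\norm{f}_r^2:=r^{-n}\int_{B_r(0)}|f|^2 .
\]

\subsection{Minimizers and frequency}

The following facts can be found in \cite{GS92,KS93,CTV05,TT12,WZ10}; see also \cite[Section 2]{OV}. A map $u\in H^1_{loc}(D;\Sigma)$ is a minimizer if and only if
\begin{equation}\label{e:class S}
\Delta u_i\ge0\quad\text{and}\quad\Delta\hat u_i\le0\qquad\text{for all }i.
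\end{equation}
Minimizers are locally Lipschitz, with bounds depending on their $L^2$ norm. A sequence of minimizers which is bounded in $L^2_{loc}$ subconverges to a minimizer, locally uniformly and in $H^1_{loc}$. If $u$ and $v$ are minimizers, then $d(u,v)$ is subharmonic.

For $u\not\equiv0$, let $H(x,r):=\int_{\Sp^{n-1}}|u(x+r\omega)|^2d\omega$, which is positive, and set
\[
u_{x,r}:=\frac{u(x+r\,\cdot)}{H(x,r)^{1/2}},\qquad \N(x,r):=\int_{B_1}|\nabla u_{x,r}|^2,\qquad\rho(x,r):=\norm{r\partial_ru_{x,r}}_{L^2(\Sp^{n-1})}.
\]
Thus $\rho$ is the norm of the part of the radial derivative of $u_{x,r}$ on $\Sp^{n-1}$ which is orthogonal to $u_{x,r}$. For almost every $r$,
\begin{equation}\label{e:almgren}
r\partial_rH=2\N H,\qquad r\partial_r\N=2\rho^2 .
\end{equation}
The frequency is $\lambda(x):=\N(x,0^+)$. A \textit{blow-up} at $x\in\F(u)$ is a limit of $u_{x,r_j}$ with $r_j\to0$, and it is a cone of degree $\lambda(x)$. A cone of degree $\lambda$ is invariant under translation by any point at which its frequency is at least $\lambda$.

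The next lemma goes back to \cite{GS92,Sun}.

\begin{lemma}\label{l:clean}(Clean-up)
Let $u^j\to u\not\equiv0$ be minimizers in a connected open set. If $u_i\equiv0$ in an open subset $D'$, then on each compact subset of $D'$ we have $u^j_i\equiv0$ for large $j$.
\end{lemma}

\begin{proof}
For $x$ in the compact set and $r\le4r_0$, with $r_0$ small, the frequencies of the $u^j$ are uniformly bounded. Hence $\sup_{B_r(x)}|u^j|$ is uniformly doubling for $r\le r_0$, and the maps $u^j_{x,r}$ lie in a compact family of non-zero minimizers. Put $\vartheta(r):=\sup_{B_r(x)}u_i^j/\sup_{B_r(x)}|u^j|$.

Zero sets of non-zero minimizers are Lebesgue null. So if $\vartheta(r)$ is small, then $\{u_i^j>0\}$ fills a small fraction of $B_r(x)$, and the mean value inequality gives $\vartheta(r/2)\le\vartheta(r)/2$. Since $\vartheta(r_0)\to0$ uniformly in $x$, for large $j$ we have $\vartheta(2^{-m}r_0)\to0$ as $m\to\infty$. This is impossible if $u_i^j(x)>0$.
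\end{proof}

\subsection{Jacobi fields}

Let $u\not\equiv0$ be a minimizer in a connected open set $D$. Gluing trivial line bundles over the phases with a change of sign across each wall gives a flat real line bundle $L_u$ over the connected set $D\setminus\sing(u)$. We identify its sections with real functions $w$ on $\{u\ne0\}$. Near a wall between the phases $i$ and $l$, the section is represented by $w\,(\chi_{\{u_i>0\}}-\chi_{\{u_l>0\}})$.

\begin{definition}
A \textit{Jacobi field} on $u$ is a harmonic section of $L_u$ which is locally bounded in $D$.
\end{definition}

Examples are $|u|$ and $\partial_e|u|$ for $e\in\R^n$. By Theorem \ref{t:known}(iii), $\sing(u)$ has zero capacity. Hence $|w|$ is subharmonic in $D$ for every Jacobi field $w$. Moreover, $\nabla w\in L^2_{loc}(D)$, and $w$ is a limit in $H^1_{loc}$ of sections which vanish near $\sing(u)$.

\begin{lemma}\label{l:linear}(Linearization)
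Let $u^j,v^j\to u\not\equiv0$ be minimizers in $D$.
\begin{enumerate}
\item Jacobi fields $w^j$ on $u^j$ which are bounded in $L^2_{loc}(D)$ subconverge to a Jacobi field on $u$, in $L^2_{loc}(D)$ and locally uniformly in $\{u\ne0\}$.
\item If $\eps_j>0$ and $d(u^j,v^j)/\eps_j$ is bounded in $L^2_{loc}(D)$, then $(|v^j|-|u^j|)/\eps_j$ subconverges in the same sense to a Jacobi field $w$ on $u$, and $d(u^j,v^j)/\eps_j\to|w|$ in $L^2_{loc}(D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $|w^j|$ and $d(u^j,v^j)/\eps_j$ are subharmonic, hence locally uniformly bounded. By Lemma \ref{l:clean}, near a point outside $\sing(u)$ the maps $u^j$ and $v^j$ use at most two fixed phases $i,l$. There $u_i^j-u_l^j$ and $v_i^j-v_l^j$ are harmonic and converge smoothly, and $d(u^j,v^j)$ is the absolute value of their difference. Both claims now follow from compactness for harmonic functions and dominated convergence.
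\end{proof}

\subsection{The index of a cone}

Let $U$ be a cone of degree $\lambda$. By Kato's inequality and the Sobolev embedding, the Friedrichs Laplacian on sections of $L_U$ over $\Sp^{n-1}\setminus\sing(U)$ has discrete spectrum and bounded eigensections $\varphi_a$. Write the eigenvalues, with multiplicity, as $\nu_a(\nu_a+n-2)$, where $0\le\nu_1\le\nu_2\le\dots$. Then $|x|^{\nu_a}\varphi_a$ is a Jacobi field. By separation of variables, every Jacobi field on $U$ in a ball about $0$ has an expansion
\begin{equation}\label{e:expansion}
w=\sum_a w_a|x|^{\nu_a}\varphi_a,\qquad\norm{w}_r^2=\sum_a\frac{w_a^2}{n+2\nu_a}r^{2\nu_a}.
\end{equation}

\begin{definition}\label{d:index}
We set $\ind(U):=\#\{a:\nu_a<\lambda\}$. A number $\sigma$ is \textit{admissible} for $U$ if neither $\sigma$ nor $\sigma-1$ is one of the $\nu_a$.
\end{definition}

Given minimizers $u,v_1,\dots,v_l$ with $0\le l\le n$, and a subspace $V\subset\R^n$ which may be $\{0\}$, define
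\begin{equation}\label{e:G}
G(r)^2:=\sum_{i=1}^l\norm{d(u,v_i)}_r^2+r^2\norm{\nabla_Vu}_r^2 .
\end{equation}

\begin{lemma}\label{l:three}(Three annuli)
Let $\sigma$ be admissible for $U$. If $u,v_1,\dots,v_l$ are sufficiently close to $U$ in $L^2(B_4)$, then
\[
2G(1)^2\le 4^{-2\sigma}G(4)^2+4^{2\sigma}G(1/4)^2 .
\]
In particular, $G(1)>4^{-\sigma}G(4)$ implies $G(1/4)>4^{-\sigma}G(1)$, and $G(1)\ge4^\sigma G(1/4)$ implies $G(4)\ge4^\sigma G(1)$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples converging to $U$ and divide by $G(1)$. By Lemma \ref{l:linear} and \eqref{e:expansion}, $G(r)^2/G(1)^2$ subconverges for $r<4$ to $\sum_\nu A_\nu r^{2\nu}$, where $A_\nu\ge0$, $\sum A_\nu=1$, and $\nu$ runs over the numbers $\nu_a$ and $\nu_a+1$. By Fatou's lemma, $\sum_\nu A_\nu(16^{\nu-\sigma}+16^{\sigma-\nu}-2)\le0$. This is impossible, since no $\nu$ equals $\sigma$.
\end{proof}

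\section{Cones of small index}\label{s:cones}

This section relates the index to the combinatorics of the interface. The use of Courant's theorem and Euler's formula for two-valued eigenfunctions on $\Sp^2$ follows \cite{HHT}; see also \cite{TW}.

\begin{lemma}\label{l:courant}
A cone $U$ has at most $\ind(U)+1$ chambers.
\end{lemma}

\begin{proof}
Suppose not. The restrictions of $|U|$ to $\ind(U)+1$ of the chambers span a space of sections on $\Sp^{n-1}$ with Rayleigh quotient $\lambda(\lambda+n-2)$. Some non-zero element of this space is orthogonal to all $\varphi_a$ with $\nu_a<\lambda$, and is therefore an eigensection. It vanishes on a remaining chamber, which contradicts unique continuation.
\end{proof}

Let $w\not\equiv0$ be a bounded solution of $\Delta w+\mu w=0$ with values in a flat line bundle over a punctured disc in $\Sp^2$. After passing to the double cover if necessary, $w$ extends analytically across the puncture. So its nodal set near the puncture consists of $m\ge0$ arcs, it vanishes there to order $m/2$, and $m$ is odd exactly when the monodromy is $-1$. In particular, by Theorem \ref{t:known}, the zero set of a cone in $\R^3$ meets $\Sp^2$ in a finite graph, possibly with some closed curves, whose vertices have valences $m_a\ge3$. If such a graph has $f$ faces, Euler's formula gives
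\begin{equation}\label{e:euler}
\sum_a(m_a-2)\le2(f-2),
\end{equation}
with equality only if the graph is connected.

\begin{proposition}\label{p:classification}
If $U$ is a cone in $\R^3$ of degree $\lambda>3/2$ and $\ind(U)\le3$, then $U$ is a quadruple cone.
\end{proposition}

\begin{proof}
By Lemma \ref{l:courant} and \eqref{e:euler}, the number $b$ of vertices of odd valence is $0$, $2$ or $4$. If $b=4$, then \eqref{e:euler} is an equality with $f=4$, and $U$ is a quadruple cone.

If $b=0$, then $L_U$ is trivial and $|U|$ is the absolute value of a harmonic polynomial of degree at least $2$. The affine functions then give $\ind(U)\ge4$.

Suppose $b=2$, with odd vertices $p_1,p_2$. If $U$ is invariant in some direction, then $|U|=c|\mathrm{Re}\,z^{m/2}|$ in suitable coordinates, with $m\ge5$ odd. The real and imaginary parts of $z^{1/2}$ and $z^{3/2}$ give $\ind(U)\ge4$. Otherwise the fields $\partial_e|U|$ form a three-dimensional space of degree $\lambda-1$, which must be the lowest eigenspace. The term of order $1/2$ at $p_1$ has two real coefficients, so some non-zero $w$ in this space has at least three nodal arcs at $p_1$. The only point at which the nodal graph of $w$ can have valence one is $p_2$. Hence this graph contains a Jordan curve. The restriction of $w$ to one side of the curve is again a lowest eigensection, which contradicts unique continuation.
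\end{proof}

\section{A {\L}ojasiewicz inequality for cross-sections}\label{s:loj}

Throughout this section, $U$ is a cone in $\R^3$ of degree $\lambda$, and
\[
\mu:=\lambda(\lambda+1),\qquad F(v):=\int_{\Sp^2}|\nabla v|^2-\mu|v|^2 .
\]
Our goal is the following inequality.

\begin{proposition}\label{p:loj}
There are $\delta>0$ and a non-decreasing $\phi:(0,1]\to(0,\infty)$ with $\int_0^1ds/\phi(s)<\infty$ with the following property. Let $u$ be a minimizer in $B_R\subset\R^3$. For almost every $r<R$ such that $\sup_{\Sp^2}d(u_{0,r},U)\le\delta$ and $0<\N(0,r)-\lambda\le\delta$, we have
\[
\rho(0,r)\ge\phi(\N(0,r)-\lambda).
\]
\end{proposition}

The difficulty is that a junction of $U$ may split into several junctions at very different scales. We first treat a linear problem in which the positions of the junctions are parameters.

\subsection{Sections with moving branch points}

Choose disjoint closed discs $K_1,\dots,K_l\subset\Sp^2\cap\{U\ne0\}$ of small radius which cover all but a small area of $\Sp^2$, and let $K$ be their union. Apply the Poincar\'e inequality on each $K_a$, and the H\"older and Sobolev inequalities on $\Sp^2\setminus K$. This gives $\Lambda<\infty$ such that
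\begin{equation}\label{e:poincare}
(3\mu+2)\int_{\Sp^2}f^2\le\frac14\int_{\Sp^2}|\nabla f|^2+\Lambda\sum_a\Big(\int_{K_a}f_a\Big)^2
\end{equation}
whenever $f\in H^1(\Sp^2)$, $f_a\in H^1(K_a)$ and $|f_a|=|f|$ on $K_a$. Fix open discs $K'_a\supset K_a$ with disjoint closures in $\{U\ne0\}$.

For even $b\ge0$, let $P_b$ be the set of $b$-tuples of distinct points of $\Sp^2\setminus\bigcup K_a'$. For $p\in P_b$, let $L_p$ be the flat real line bundle with monodromy $-1$ about each point of $p$. Given trivializations of $L_p$ over the $K_a$, put $c(v):=(\int_{K_a}v)_a\in\R^l$.

\begin{definition}
$\mathcal L_b$ is the set of $(p,c,\alpha)\in P_b\times\R^l\times\R^l$ such that, for some choice of these trivializations, there is an $H^1$ section $v$ of $L_p$ with
\begin{equation}\label{e:forced}
-\Delta v-\mu v=\sum_a\alpha_a\chi_{K_a},\qquad c(v)=c,
\end{equation}
and with no term of order $1/2$ at any point of $p$. Note that then $F(v)=\alpha\cdot c$.
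\end{definition}

Below, \textit{definable} means definable in the o-minimal structure $\R_{an,\exp}$ generated by the restricted analytic functions and the exponential \cite{DM94}. We use two standard properties \cite{DM96}. A definable family of non-empty sets has a definable selection. A definable function of one variable is piecewise $C^1$ and monotone.

\begin{lemma}\label{l:definable}
The set $\mathcal L_b$ is definable.
\end{lemma}

\begin{proof}
Call a definable set $Z\subset P_b$ \textit{good} if the part of $\mathcal L_b$ over $Z$ is definable. If finitely many good sets did not cover $P_b$, their complements would all belong to some ultrafilter. So it suffices to fix an ultrafilter on $P_b$ and find a good set in it. All limits in this proof are taken along this ultrafilter.

\textit{Step 1: decomposition of the sphere.} Use a stereographic coordinate $z$ with pole in $K$, so that the points $p_a$ stay bounded. Put $z_o:=(z-o)/(1+\bar oz)$ and $D(o,t):=\{|z_o|<t\}$.

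We build a finite tree whose nodes are sets of indices. The root is $\{1,\dots,b\}$, with scale $1$. The children of the root, or of any node $I$ with $|I|\ge2$ and scale $s_I$, are the classes of the relation $\lim|p_a-p_{a'}|/s_I=0$ on $I$. A child $J$ has center $o_J:=p_{\min J}$ and scale $s_J:=\operatorname{diam}\{p_a:a\in J\}$. Singletons are leaves. The construction terminates, because a node other than the root or a leaf has at least two children.

Fix a small $\tau>0$. To each node $I$ which is not a leaf we attach the \textit{thick piece}
\[
D(o_I,2s_I)\setminus\bigcup_{J\text{ child of }I}D(o_J,\tau s_I),
\]
where the first disc is replaced by $\Sp^2$ for the root. To each child $J$ of $I$ we attach the \textit{neck} $D(o_J,\tau s_I)\setminus D(o_J,2s_J)$. For a leaf, this is a disc with one branch point at its center. Otherwise it is an annulus whose ratio of radii $\eps_J:=2s_J/(\tau s_I)$ tends to $0$. Let $\theta(p)$ be the list of all the quantities
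\[
o_J,\quad s_J,\quad (o_J-o_I)/s_I,\quad\eps_J^{1/2},\quad\eps_J\log\eps_J,\quad1/\log\eps_J
\]
which are defined. The map $\theta$ is definable and has a finite limit $\theta_0$. If $\tau$ is small and $\theta(p)$ is near $\theta_0$, the thick pieces and necks partition $\Sp^2$, and $K$ lies in the thick piece of the root.

Use the variable $(z-o_I)/s_I$ on each thick piece other than that of the root. Each boundary circle, parametrized by its own angle $\arg z_o$, is the image of the unit circle under a M\"obius map which depends analytically on $\theta$ near $\theta_0$. Cutting off these maps gives diffeomorphisms from a fixed domain onto the thick piece. They depend analytically on $\theta$ in the $C^1$ norm, respect the angles, and are the identity on $K$. Thus the $H^1$ sections over all thick pieces form a fixed Hilbert space $\mathcal H$, and the contribution of these pieces to $F$ is a quadratic form which is analytic in $\theta$. It is coercive up to a compact form.

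\textit{Step 2: the necks.} Write a neck as $\{s<r<t\}$ with $r=|z_{o_J}|$, $t\le\tau$ and $\eps=s/t$. The Fourier modes of order $\pm m$, where $0\le m\in\mathbb Z+|J|/2$, solve
\[
f''+r^{-1}f'-m^2r^{-2}f+Vf=0,\qquad V=\frac{4\mu}{(1+r^2)^{2}}=\sum_{i\ge0}V_ir^{2i}.
\]
The Frobenius solutions are $r^mA$ and $r^{-m}B+\kappa r^mA\log r$, where $A=\sum a_jr^{2j}$, $B=\sum b_jr^{2j}$ and
\begin{gather*}
4j(j+m)a_j=-\sum_{i<j}V_{j-1-i}a_i,\\
4j(j-m)b_j+2\kappa(2j-m)a_{j-m}=-\sum_{i<j}V_{j-1-i}b_i .
\end{gather*}
Here $a_0=1$, and $a_j=0$ for $j<0$. For $m>0$ we take $b_0=1$, with $\kappa=0$ if $m\notin\mathbb Z$ and $b_m=0$ if $m\in\mathbb Z$. For $m=0$ we take $b_0=0$ and $\kappa=1$. Choose $R$ with $\sum|V_i|R^{-i-1}\le1/2$. Induction gives $|a_j|\le R^j/2$ and $|b_j|\le R^j$ for $j\ge1$, and $|\kappa|\le R^m$, for every $m$.

Consider the basis
\[
f^+=(r/t)^mA,\qquad f^-=(s/r)^m\big(B+\kappa r^{2m}A\log(r/t)\big),
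\]
where $f^-$ is divided by $\log\eps$ if $m=0$. The values of $f^\pm$ and $r(f^\pm)'/(1+m)$ at $r=t$ and $r=s$ are holomorphic functions of
\[
(t,\ \eps^{1/2},\ \eps\log\eps,\ 1/\log\eps),
\]
bounded uniformly in $m$ on a fixed polydisc about $0$. On a smaller polydisc, the matrix of boundary values of $f^\pm$ is within $1/2$ of the identity for all $m$. So, for small $\tau$, the Dirichlet problem for $\Delta+\mu$ on the neck is uniquely solvable. The energy of the solution is a bounded quadratic form in the $H^{1/2}$ boundary values, and it is analytic in $\theta$ near $\theta_0$. For a leaf the same holds, using only $f^+$. These forms are non-negative on the modes $m\ne0$, because $m^2r^{-2}\ge V$ on the neck.

\textit{Step 3: conclusion.} Adding all contributions gives an analytic family $Q(\theta)$ of self-adjoint operators on $\mathcal H$, with $Q(\theta_0)$ Fredholm. Fix one of the finitely many choices of trivializations, and write $\ell:\mathcal H\to\R^l$ for the map $v\mapsto c(v)$. The conditions defining $\mathcal L_b$ become
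\[
Q(\theta)v=\ell^*\alpha,\qquad\ell v=c,\qquad\beta v=0,
\]
where $\beta$ lists the Fourier coefficients of order $\pm1/2$ on the circles around the leaves. Let $\Pi$ be the orthogonal projection onto $\ker Q(\theta_0)$. For $\theta$ near $\theta_0$, the first equation is equivalent to
\[
v=(Q(\theta)+\Pi)^{-1}(\xi+\ell^*\alpha),\qquad\Pi v=\xi\in\ker Q(\theta_0).
\]
We obtain finitely many linear equations in $(\xi,c,\alpha)$, whose coefficients are analytic near a closed cube centered at $\theta_0$. The set of $p$ for which $\theta(p)$ lies in this cube is good, and it belongs to the ultrafilter.
\end{proof}

\begin{lemma}\label{l:KL}
Fix $b_0$, and for $s>0$ let
\[
\psi(s):=\inf\{|\alpha|:(p,c,\alpha)\in\mathcal L_b,\ b\le b_0,\ |c|\le8,\ \alpha\cdot c=s\}.
\]
Then $\psi$ is positive and non-decreasing, and $\int_0^1ds/\psi(s)<\infty$.
\end{lemma}

\begin{proof}
We first claim that $\dot\alpha\cdot c=\alpha\cdot\dot c$ along any $C^1$ curve $(p,c,\alpha)(s)$ in $\mathcal L_b$. For $s'$ near $s$, choose diffeomorphisms $\Phi_{s'}$ of $\Sp^2$ which are $C^1$ in $s'$, equal the identity near $K$ and for $s'=s$, and send $p(s)$ to $p(s')$. They identify the bundles. There are only finitely many choices of trivializations over $K$. So, for all but countably many $s$, the choices at $s$ and $s'$ agree along some sequence $s'\to s$. By continuity it is enough to treat such $s$.

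Let $v$ be the solution at $s$, and let $v'$ be the pull-back of the solution at $s'$. Let $\mathcal B$ be the bilinear form of $F$, and let $\mathcal B'$ be its pull-back. By \eqref{e:poincare}, the form $F+\Lambda|c(\cdot)|^2$ is coercive, so \eqref{e:forced} gives $\norm{v'-v}_{H^1}=O(|s'-s|)$. Hence
\[
\alpha(s')\cdot c(s)-\alpha(s)\cdot c(s')=(\mathcal B'-\mathcal B)(v',v)=(\mathcal B'-\mathcal B)(v,v)+O(|s'-s|^2).
\]
The derivative of $\mathcal B'(v,v)$ at $s'=s$ is an inner variation of $F$ supported away from $K$. It vanishes, because the stress-energy tensor of $v$ is divergence free away from $K$ and $p$, and is bounded near $p$. This proves the claim.

Clearly $\psi(s)\ge s/8$. Since $\mathcal L_b$ is invariant under scaling of $(c,\alpha)$, $\psi$ is non-decreasing. If $\psi\equiv\infty$, we are done. Otherwise, Lemma \ref{l:definable} gives a definable curve $(p,c,\alpha)(s)$ with $|c|\le8$, $\alpha\cdot c=s$ and $|\alpha|\le2\psi(s)$. For small $s$, it lies in one $\mathcal L_b$, is $C^1$, and has monotone coordinates, so $\int_0|\dot c|\,ds<\infty$. By the claim, $1=2\alpha\cdot\dot c\le4\psi|\dot c|$, and the lemma follows.
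\end{proof}

\subsection{Proof of Proposition \ref{p:loj}}

Rescale so that $r=1$ and $H(0,1)=1$. Put $z:=u|_{\Sp^2}$, $e:=\N(0,1)-\lambda$ and $\rho:=\rho(0,1)$. We will take $\phi\le\delta$, so we may assume that $\rho\le\delta$. At almost every radius we have the identities
\[
\int_{B_1}|\nabla u|^2=\int_{\Sp^2}u\cdot\partial_ru=\int_{\Sp^2}|\nabla z|^2-|\partial_ru|^2,
\]
which give
\begin{equation}\label{e:Fz}
F(z)=(2\lambda+1)e+e^2+\rho^2 .
\end{equation}

\textit{Step 1: an auxiliary minimizer.} Let $i(a)$ be the phase of $U$ on $K_a'$. For small $\delta$, $z$ has the same phase there. For $v\in H^1(\Sp^2;\Sigma)$, put $c_a(v):=\int_{K_a}\hat v_{i(a)}$ and
\[
J(v):=F(v)+\Lambda|c(v)-c(z)|^2 .
\]
On $K_a$, the distance $d:=d(z,v)$ equals $|\hat v_{i(a)}-\hat z_{i(a)}|$. So \eqref{e:poincare} gives
\begin{equation}\label{e:poincare2}
(3\mu+2)\int d^2\le\frac14\int|\nabla d|^2+\Lambda|c(v)-c(z)|^2 .
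\end{equation}
Since $|\nabla d|\le|\nabla v|+|\nabla z|$ and $|v|\le d+|z|$, the functional $J$ is coercive. From now on, $v$ is a minimizer of $J$.

Let $z_t$, $0\le t\le1$, be the pointwise geodesic from $z$ to $v$. Then $c(z_t)$ is affine in $t$. Any two points of $\Sigma$ lie in a union of two rays, which is isometric to $\R$. Hence (cf.\ \cite{KS93})
\begin{equation}\label{e:convex}
F(z_t)\le(1-t)F(z)+tF(v)-t(1-t)\int\big(|\nabla d|^2-\mu d^2\big).
\end{equation}
Insert this in $J(z_t)\ge J(v)$, let $t\to1$, and use \eqref{e:poincare2}. We find
\begin{equation}\label{e:gain}
\mathcal D:=F(z)-F(v)\ge(2\mu+2)\int d^2+\Lambda|c(v)-c(z)|^2 .
\end{equation}
In particular, \eqref{e:convex} gives $F(z_t)\le F(z)-t\mathcal D/2$.

We now compare $u$ with $r^\lambda z_{\vartheta(1-r)}$ in $B_1$, where $\vartheta=\vartheta(\lambda)$ is small. After an integration by parts in $r$,
\[
e\le\int_0^1r^{2\lambda}\Big(F(z_{\vartheta(1-r)})+\vartheta^2r^2\int d^2\Big)dr\le\frac{F(z)}{2\lambda+1}-\frac{\mathcal D}{C}.
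\]
Together with \eqref{e:Fz}, this gives
\begin{equation}\label{e:D}
\mathcal D\le C(e^2+\rho^2).
\end{equation}

\textit{Step 2: $v$ solves the linear problem.} Put $\alpha:=\Lambda(c(z)-c(v))$. For $\varphi\ge0$, moving $v$ a distance $t\varphi$ towards the end of the $i$-th ray replaces $\hat v_i$ by $\hat v_i+t\varphi$, and $F(v)=F(\hat v_i)$. For $i=i(a)$ this variation gives
\[
-\Delta\hat v_i\ge\mu\hat v_i+\alpha_a\chi_{K_a}\qquad\text{in a fixed neighborhood of }\overline{K_a'}.
\]
The right-hand side is bounded in $L^2$. So at each point of $K_a'$, $\hat v_i$ is at least its average over the disc of radius $t$, minus $Ct$. By \eqref{e:gain} and \eqref{e:D}, $v$ is $C\delta$-close to $U$ in $L^2$. Choosing first $t$ and then $\delta$ small, we see that $\hat v_i$ has a positive lower bound on $K_a'$. Variations of both signs are then allowed in $K_a'$, and the inequality is an equality there.

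Off $K$, the same variations and the variations $v_i\mapsto(v_i-t\varphi)_+$ show that $r^\lambda v$ satisfies \eqref{e:class S} in the cone over $\Sp^2\setminus K$. So $v$ is Lipschitz, and by Theorem \ref{t:known} and Section \ref{s:cones} its zero set is a finite graph. At most $l$ faces of this graph meet $K$. Every other face has first Dirichlet eigenvalue $\mu$, so its area is bounded below in terms of $\mu$. By \eqref{e:euler}, the number $b$ of odd vertices is at most some $b_0=b_0(U)$.

If $p$ lists the odd vertices, then $|v|$ defines a Lipschitz section of $L_p$ which solves \eqref{e:forced}. Also $|c(v)|\le\int|v|\le8$. Thus $(p,c(v),\alpha)\in\mathcal L_b$ and $\alpha\cdot c(v)=F(v)$.

\textit{Step 3: conclusion.} By \eqref{e:Fz}, $F(v)+\mathcal D\ge2e$. If $F(v)\ge e$, then $\psi(e)\le|\alpha|\le(\Lambda\mathcal D)^{1/2}$. Otherwise $\sqrt e\le\mathcal D^{1/2}$. In both cases, \eqref{e:D} gives
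\[
\psi_1(e):=\min\{\psi(e),\sqrt e\}\le C(e+\rho).
\]
By Lemma \ref{l:KL}, $e/\psi_1(e)\le\int_0^eds/\psi_1(s)\to0$ as $e\to0$. So for small $\delta$ the term $Ce$ can be absorbed, and we may take $\phi:=\min\{\delta,\psi_1/(2C)\}$. \qed

\section{Uniqueness of blow-ups}\label{s:unique}

In this section, $k:=n-3$, and points of $\R^n$ are written $(x,y)\in\R^3\times\R^k$. The failure of invariance in $y$ is measured by
\[
\eps(r):=r\norm{\nabla_yu}_r\,H(0,r)^{-1/2}.
\]
We first show that the approximating cone hardly moves as long as a power of $\eps$ is summable.

\begin{lemma}\label{l:drift}(Drift estimate)
Let $U$ be a cone of degree $\lambda$ which does not depend on $y$. There are $\delta,C>0$ and a modulus of continuity $\omega$ with the following property. Let $u$ be a minimizer in $B_{16t_0}$ with
\[
\lambda\le\N(0,0^+)\le\N(0,16t_0)\le\lambda+\delta,
\]
and put $t_m:=4^{-m}t_0$. If $\norm{u_{0,t_m}-U}_{L^2(\Sp^{n-1})}\le\delta$ for $0\le m\le M$, then
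\[
\int_{t_{M+1}}^{4t_0}\rho(0,r)\frac{dr}r\le\omega\big(\N(0,16t_0)-\lambda\big)+C\sum_{m=0}^M\eps(16t_m)^{\frac1{n+2}} .
\]
\end{lemma}

The left-hand side is the length of the curve $r\mapsto u_{0,r}$ in $L^2(\Sp^{n-1})$.

\begin{proof}
Put $e_m:=\N(0,t_m)-\lambda\ge0$ and $a_m:=(e_{m-1}-e_m)^{1/2}$. By \eqref{e:almgren}, the left-hand side is at most $\sum_{m=0}^{M+1}a_m$.

Fix $m\le M$ and replace $u$ by $u_{0,t_m}$. By compactness, for small $\delta$ this map is uniformly Lipschitz in $B_8$ and as close to $U$ there as we wish, uniformly and in $H^1$. Put $\beta:=\norm{\nabla_yu}_8^{2/(n+2)}$ and $Z:=B^3_4\times B^k_1$. The Poincar\'e inequality in $y$ and the Lipschitz bound give
\[
d(u(x,y),u(x,0))\le C\beta\qquad\text{in }Z .
\]

Let $v$ be the minimizer in $B_4^3$ with boundary values $u(\cdot,0)$. We also regard it as a minimizer in $Z$ which does not depend on $y$. Fix $0\le\chi\in C_c^\infty(B_1^k)$ with integral $1$, and put $f(x):=\int d(u,v)\chi\,dy$. The function $d(u,v)$ is subharmonic, and its oscillation in $y$ is at most $C\beta$. So $\Delta f\ge-C\beta$ in $B^3_4$, while $f\le C\beta$ on $\partial B_4^3$. Hence $d(u,v)\le C\beta$ in $Z$. The measures $\Delta u_i$ and $\Delta v_i$ are non-negative and have locally bounded mass, so an integration by parts gives
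\begin{equation}\label{e:H1}
\int_{B_3^3\times B^k_{1/2}}|\nabla(u-v)|^2\le C\beta .
\end{equation}

Let $\N_v$ and $\rho_v$ refer to $v$ as a map on $\R^3$. By \eqref{e:almgren},
\[
\int_{B_4\setminus B_1}|(x,y)\cdot\nabla u-\N(0,1)u|^2\le Ca_m^2 .
\]
With \eqref{e:H1}, this gives $\rho_v(0,s)\le C(a_m+\beta^{1/2})$ for a set of $s\in(2,3)$ of positive measure. Next, the average of $|v|^2$ over $\partial B_r\subset\R^n$ is a fixed weighted mean of its averages over the two-dimensional spheres of radius $tr$, $0<t\le1$. So \eqref{e:almgren} gives
\[
4^{\N(0,1)}\le\frac{H(0,2)}{H(0,1)}\le4^{\N_v(0,2)}+C\beta,\qquad\text{and hence}\qquad\N_v(0,s)-\lambda\ge e_m-C_1\beta .
\]

If $e_m\le2C_1\beta$, then $a_{m+1}\le e_m^{1/2}\le C\beta^{1/2}$. Otherwise, Proposition \ref{p:loj} for the cross-section of $U$ gives $\phi(e_m/2)\le C(a_m+\beta^{1/2})$. With $\Psi(t):=\int_0^tds/\phi(s/2)$, it follows that
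\[
a_{m+1}^2=e_m-e_{m+1}\le C(a_m+\beta^{1/2})\big(\Psi(e_m)-\Psi(e_{m+1})\big).
\]
In both cases,
\[
a_{m+1}\le\tfrac12a_m+C\big(\Psi(e_m)-\Psi(e_{m+1})\big)+C\eps(16t_m)^{\frac1{n+2}} .
\]
Summing over $m$ proves the lemma, with $\omega(t)=C(\sqrt t+\Psi(t))$.
\end{proof}

\begin{proposition}\label{p:unique}
Let $u\not\equiv0$ be a minimizer. Outside a set of dimension at most $n-4$, every point of $\F(u)$ has a unique blow-up, and this blow-up is invariant along an $(n-3)$-dimensional subspace.
\end{proposition}

\begin{proof}
\textit{Step 1: the exceptional set.} Call $q\in\F(u)$ \textit{spanning} if there are $r_j\to0$ and points $q^j_1,\dots,q^j_k\in\F(u)$ such that $\lambda(q^j_i)\to\lambda(q)$ and the vectors $(q^j_i-q)/r_j$ converge to linearly independent vectors $y_1,\dots,y_k$.

Suppose that $q$ is not spanning. Then for each $\tau>0$ there is $\eta>0$ such that, for all $r<\eta$, the set
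\[
\{q'\in\F(u)\cap B_r(q):|\lambda(q')-\lambda(q)|<\eta\}
\]
lies within $\tau r$ of a $(k-1)$-plane through $q$. Divide the non-spanning points into countably many sets, according to $\eta$ and the approximate value of $\lambda$. The usual covering argument \cite[Section 3.4]{SimonBook} bounds the dimension of each set by a number which tends to $k-1$ as $\tau\to0$. So the non-spanning points have dimension at most $n-4$.

\textit{Step 2: set-up.} Let $0$ be spanning, with frequency $\lambda$. After passing to a subsequence, $u_{0,r_j}\to U$. The frequency of $U$ at $y_i$ is at least $\lambda$, so $U$ is invariant along the span of the $y_i$. We take this span to be $V:=\{0\}\times\R^k$. Let $u^j$ be $u_{0,r_j}$ composed with a rotation, chosen so that the points $q_i^j/r_j$ become points $y_i^j\in V$ and the rotations tend to the identity. Put $v_i^j:=u^j(\cdot+y_i^j)$. Then $u^j\to U$ and $v_i^j\to U$.

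Let $R_j\to\infty$ with $R_jr_j\to0$. By monotonicity, the frequencies of $u^j$ and $v^j_i$ about $0$ tend to $\lambda$ uniformly on $(0,CR_j]$, for every $C$. That of $u^j$ is at least $\lambda$. We write $o(1)$ for quantities which tend to $0$ as $j\to\infty$, uniformly in the radii involved.

Let $G_j$ be the quantity \eqref{e:G} formed from $u^j$, $V$, and either all or none of the $v_i^j$. Let $H_j$ be the height of $u^j$, and put $\gamma_j(r):=G_j(r)H_j(0,r)^{-1/2}$. This bounds the quantity $\eps(r)$ of $u^j$. Suppose that $r\le16R_j$ and $\gamma_j(r)\le1$. Rescale all the maps by $r$ and divide them by $H_j(0,r)^{1/2}$. The resulting maps subconverge in $H^1_{loc}$ to $\lambda$-homogeneous maps. This has two consequences.
\begin{itemize}
\item[(a)] If $r\le16R_j$ and $\gamma_j(r)\le1$, then $\gamma_j(4^{\pm1}r)=\gamma_j(r)+o(1)$.
\item[(b)] If moreover $\gamma_j(r)=o(1)$ and $\norm{u^j_{0,r}-U}_{L^2(\Sp^{n-1})}=o(1)$, then Lemma \ref{l:three} applies at scale $r$ for large $j$.
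\end{itemize}

\textit{Step 3: there is no growth towards small scales.} Form $G_j$ with all the $v_i^j$. Let $\sigma'<\lambda$ be admissible and fix $t_0>0$. We claim that
\begin{equation}\label{e:no growth}
G_j(t_0/4)\le4^{-\sigma'}G_j(t_0)\qquad\text{for large }j .
\end{equation}
Suppose that this fails along a subsequence. Put $t_m:=4^{-m}t_0$, and let $\delta$ be as in Lemma \ref{l:drift}. We show by induction that, for large $j$ and all $m\ge0$,
\begin{equation}\label{e:induction}
G_j(t_{m+1})>4^{-\sigma'}G_j(t_m),\qquad\gamma_j(t_m)\le1,\qquad\norm{u^j_{0,t_m}-U}_{L^2(\Sp^{n-1})}\le\delta .
\end{equation}
This holds for $m=0$. Assume it for $m\le M$. By \eqref{e:almgren},
\begin{equation}\label{e:geometric}
\gamma_j(t_{m+1})>4^{\lambda-\sigma'}\gamma_j(t_m)\qquad\text{for }m\le M .
\end{equation}
Comparing the case $m=M$ with (a), we get $\gamma_j(t_{M+1})=o(1)$. By \eqref{e:geometric}, the sum in Lemma \ref{l:drift} is then $o(1)$, uniformly in $M$. Therefore $\norm{u^j_{0,t_{M+1}}-U}_{L^2(\Sp^{n-1})}=o(1)$. By (b) and Lemma \ref{l:three}, \eqref{e:induction} holds for $m=M+1$. This completes the induction. But now \eqref{e:geometric} gives $\gamma_j(t_m)\to\infty$ as $m\to\infty$, which contradicts \eqref{e:induction}. This proves \eqref{e:no growth}.

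\textit{Step 4: there is growth towards large scales.} Fix an admissible $\sigma\in(\lambda,\lambda+1)$. We claim that there is $t_0\ge1$ such that, along a subsequence,
\begin{equation}\label{e:growth}
\norm{\nabla_yu^j}_{4t_0}\ge4^{\sigma-1}\norm{\nabla_yu^j}_{t_0}.
\end{equation}
Suppose not. Then $\eps_j:=\norm{\nabla_yu^j}_1>0$ for large $j$. By Lemma \ref{l:linear}, $\nabla_y|u^j|/\eps_j$ subconverges to a $k$-tuple $\xi$ of Jacobi fields on $U$, with $\norm{\xi}_1=1$ and $\norm{\xi}_R\le CR^{\sigma-1}$ for $R\ge1$. Moreover,
\[
d(u^j,v_i^j)\le\int_0^1|y_i^j\cdot\nabla_yu^j|(\cdot+sy_i^j)\,ds .
\]
So Lemma \ref{l:linear} also gives $d(u^j,v_i^j)/\eps_j\to|w_i|$, where
\[
w_i=\int_0^1y_i\cdot\xi(\cdot+sy_i)\,ds .
\]
By \eqref{e:expansion}, $\xi$ and the $w_i$ are finite sums of homogeneous Jacobi fields of degree at most $\sigma-1$. Let $\xi^{top}\ne0$ be the part of $\xi$ of highest degree $\nu$. Then $R^{-\nu}w_i(R\,\cdot)\to y_i\cdot\xi^{top}$ on $\{U\ne0\}$ as $R\to\infty$. Since the $y_i$ span $V$, some $w_i$ is not zero.

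Choose an admissible $\sigma'\in(\sigma-1,\lambda)$. Then $r^{-\sigma'}\norm{w_i}_r\to\infty$ as $r\to0$. On the other hand, \eqref{e:no growth} shows that $r^{-\sigma'}\lim_jG_j(r)/\eps_j$ is bounded along $r=4^{-m}$. This contradiction proves \eqref{e:growth}.

\textit{Step 5: conclusion.} Let $s_j\to0$ be any sequence of radii. Pass to a subsequence of the $r_j$ along which \eqref{e:growth} holds and $R_j:=s_j/r_j\to\infty$. Now form $G_j$ with none of the $v_i^j$, and put $t_m:=4^mt_0$. We repeat the induction of Step 3 in the opposite direction, with the hypothesis
\[
G_j(t_{m+1})\ge4^{\sigma}G_j(t_m),\qquad\gamma_j(t_m)\le1,\qquad\norm{u^j_{0,t_m}-U}_{L^2(\Sp^{n-1})}\le\delta .
\]
For $m=0$ it follows from \eqref{e:growth}. Assume it for $m\le M$, where $t_M\le R_j$. Then $\gamma_j(t_{m+1})\ge4^{(\sigma-\lambda)/2}\gamma_j(t_m)$ for $m\le M$ and large $j$. By (a), $\gamma_j(t_{M+1})$ and $\gamma_j(t_{M+2})$ are $o(1)$. Lemma \ref{l:drift}, with largest scale $t_M$, gives
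\[
\norm{u^j_{0,r}-U}_{L^2(\Sp^{n-1})}=o(1)\qquad\text{for }t_0\le r\le t_{M+1}.
\]
By (b) and Lemma \ref{l:three}, the hypothesis holds for $M+1$. The induction therefore reaches $r=R_j$, and so $u_{0,s_j}\to U$. Hence $U$ is the only blow-up at $0$.
\end{proof}

\section{Proof of Theorem \ref{t:index}}\label{s:index}

We show that two minimizers which stay near the same cone have a rapidly decaying difference, and that perturbations of the boundary data produce all of the slowly decaying Jacobi fields.

\subsection{Necessary decay}

\begin{lemma}\label{l:cone condition}
Let $U$ be a cone of degree $\lambda$, and let $\sigma<\lambda$ be admissible. There is $\delta(U,\sigma)>0$ with the following property. If $u,v$ are minimizers such that $u_{0,r}$ and $v_{0,r}$ are $\delta$-close to $U$ in $L^2(B_4)$ for all $r\le r_0$, then
\[
\norm{d(u,v)}_r\le4^{-\sigma}\norm{d(u,v)}_{4r}\qquad\text{for all }r\le r_0 .
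\]
\end{lemma}

\begin{proof}
Suppose that the inequality fails at $r$. Let $a\ge a'$ be the values of $H(0,r)^{1/2}$ for the two maps. Then $d(u,v)(r\,\cdot)/a$ is $C\delta$-close in $L^2(B_4)$ to $(1-a'/a)|U|$, which is homogeneous of degree $\lambda>\sigma$. So the failure of the inequality forces $1-a'/a\le C\delta$. Thus both rescaled maps, divided by $a$, are close to $U$. By Lemma \ref{l:three}, the inequality also fails at $r/4$.

Iterating, we get $\norm{d(u,v)}_t\ge ct^\sigma$ along $t=4^{-m}r$, for some $c>0$. But for small $\delta$, the closeness to $U$ gives $\norm{u}_t+\norm{v}_t\le Ct^{(\sigma+\lambda)/2}$. This is a contradiction.
\end{proof}

\subsection{Perturbations of the boundary data}

Let $P$ denote harmonic extension to $\Omega$. Fix $h\in\mathrm{Lip}(\partial\Omega)$ and put $u:=u_h$. By \eqref{e:class S}, $|u|\le P[e^h|g|]$ and $\hat u_i\ge P[e^h\hat g_i]$. So near a boundary point at which $g\ne0$, the map $u$ lies in a single phase. The neighborhood can be chosen uniformly under small changes of $h$ in $C(\partial\Omega)$.

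\begin{lemma}\label{l:derivative}
For every $\eta\in\mathrm{Lip}(\partial\Omega)$ there is a unique Jacobi field $w_\eta$ on $u$ which attains the boundary values $\eta e^h|g|$ continuously. It is linear in $\eta$, and $|w_\eta|\le P[|\eta|e^h|g|]$. If $h_j,h_j'\to h$ and $(h_j'-h_j)/\eps_j\to\eta$ uniformly, with $\eps_j>0$, then $d(u_{h_j},u_{h_j'})/\eps_j\to|w_\eta|$ in $L^2_{loc}(\Omega)$.
\end{lemma}

\begin{proof}
Uniqueness, linearity and the bound follow from the maximum principle for $|w|$. For sequences as in the statement, subharmonicity gives $d(u_{h_j},u_{h_j'})/\eps_j\le CP[|g|]$. So Lemma \ref{l:linear} provides a subsequential limit $w$, which tends to $0$ at boundary points where $g=0$. Near any other boundary point, the functions $(|u_{h_j'}|-|u_{h_j}|)/\eps_j$ are harmonic and uniformly bounded, and their boundary values converge uniformly to $\eta e^h|g|$. Hence $w$ has the required boundary values. This proves existence and, by uniqueness, convergence of the whole sequence.
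\end{proof}

\begin{lemma}\label{l:runge}(Runge approximation)
Let $\overline{B_r(x_0)}\subset\Omega$. Every Jacobi field $w$ on $u$ in $B_r(x_0)$ is a limit in $L^2(B_{r/2}(x_0))$ of fields $w_\eta$ with $\eta\in X$.
\end{lemma}

\begin{proof}
Let $f\in L^2(B_{r/2}(x_0))$ be orthogonal to $w_\eta$ for all $\eta\in X$. By density, it is orthogonal to $w_\eta$ for all Lipschitz $\eta$. We must show that $\int fw=0$. Let $\mathcal H_0$ be the $H^1$ closure of the smooth sections of $L_u$ with compact support in $\Omega\setminus\sing(u)$, and let $\zeta\in\mathcal H_0$ solve $-\Delta\zeta=f$.

Choose a small ball $B$ centered on $\partial\Omega$ and disjoint from $B_r(x_0)$, such that $g\ne0$ on $B\cap\partial\Omega$ and $B\cap\Omega$ lies in one phase. Regard $\varphi\in C_c^\infty(B)$ as a section, and let $\tilde w$ minimize the Dirichlet energy in $\varphi+\mathcal H_0$. Then $|\tilde w|\in H^1(\Omega)$ is subharmonic with trace $|\varphi|$, so $|\tilde w|\le P[|\varphi|]$. In $B\cap\Omega$, $\tilde w$ is a harmonic function with trace $\varphi$ on $B\cap\partial\Omega$. Therefore $\tilde w=w_\eta$ for $\eta=\varphi/(e^h|g|)$, and
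\[
0=\int f(\tilde w-\varphi)=\int_\Omega\nabla\zeta\cdot\nabla(\tilde w-\varphi)=-\int_\Omega\nabla\zeta\cdot\nabla\varphi .
\]
Thus the extension of $\zeta$ by zero is harmonic in $B$, and so $\zeta=0$ in $B\cap\Omega$. The set $\Omega\setminus(\overline{B_{r/2}(x_0)}\cup\sing(u))$ is connected, so $\zeta$ vanishes on it. Finally, take $\chi\in C_c^\infty(B_r(x_0))$ equal to $1$ near $\overline{B_{r/2}(x_0)}$. Then $\chi w\in\mathcal H_0$, and
\[
\int fw=\int\nabla\zeta\cdot\nabla(\chi w)=\int\nabla(\chi\zeta)\cdot\nabla w=0 .\qedhere
\]
\end{proof}

\begin{lemma}\label{l:slow}
Let $U$ be a blow-up of $u$ at $x_0\in\F(u)$, let $\sigma>\nu_m(U)$, and let $r_0>0$. There are $t\le r_0$ and an $m$-dimensional subspace $E\subset X$ such that
\[
\norm{w_\eta(x_0+\cdot)}_t>4^{-\sigma}\norm{w_\eta(x_0+\cdot)}_{4t}\qquad\text{for all }\eta\in E\setminus\{0\}.
\]
\end{lemma}

\begin{proof}
Put $W_a:=|x|^{\nu_a}\varphi_a$ for $a\le m$. Every non-zero $W$ in their span satisfies $\norm{W}_{1/8}>4^{-\sigma}\norm{W}_{1/2}$. This property of an $m$-tuple is open in $L^2(B_{1/2})$. Let $u_{x_0,r_j}\to U$. By Lemma \ref{l:runge}, it is enough to approximate each $W_a$ in $L^2(B_{1/2})$ by Jacobi fields on $u_{x_0,r_j}$ in $B_1$, for all large $j$. We may then take $t=r_j/8$.

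Choose a Lipschitz function $\eta$ on $\partial B_1$ such that $\eta|U|$ is close to $\varphi_a$ in $L^1$. Lemma \ref{l:derivative}, applied in $B_1$, gives Jacobi fields on $u_{x_0,r_j}$ with boundary values $\eta|u_{x_0,r_j}|$. By Lemma \ref{l:linear}(1) and the boundary argument in the proof of Lemma \ref{l:derivative}, they converge to the Jacobi field $w$ on $U$ with boundary values $\eta|U|$. The bounded subharmonic function $|w-W_a|$ is at most the Poisson integral of $|\eta|U|-\varphi_a|$. So it is small in $B_{1/2}$.
\end{proof}

\subsection{Counting conditions}

Fix $m$. Let $\mathcal A$ be the set of pairs $(h,x)\in X\times\Omega$ such that $x\in\F(u_h)$ has a unique blow-up $U_{h,x}$, and $\ind(U_{h,x})\ge m$.

For rational $\sigma$, let $\mathcal C_\sigma$ be the set of cones $U$ of degree greater than $\sigma$ for which $\sigma$ is admissible and $\nu_m(U)<\sigma$. Every cone of index at least $m$ belongs to some $\mathcal C_\sigma$. Cover $\mathcal C_\sigma$ by countably many balls in $L^2(B_4)$, with centers $U\in\mathcal C_\sigma$ and radii $\delta(U,\sigma)/2$. Then $\mathcal A$ is a countable union of sets $\mathcal A'$, each with fixed $\sigma$, $U$ and $r_0$, such that for $(h,x)\in\mathcal A'$
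\[
U_{h,x}\in\mathcal C_\sigma,\qquad\dist(x,\partial\Omega)\ge5r_0,\qquad\norm{(u_h)_{x,r}-U}_{L^2(B_4)}\le\delta(U,\sigma)\ \text{ for }r\le r_0 .
\]

Fix $(h_0,x_0)\in\mathcal A'$. Let $E$ and $t$ be given by Lemma \ref{l:slow} for $u_{h_0}$ and $U_{h_0,x_0}$, and let $\pi:X\to E$ be a bounded projection. We claim that
\begin{equation}\label{e:lipschitz}
\norm{\pi(h'-h)}\le C\big(|x'-x|+\norm{(1-\pi)(h'-h)}\big)
\end{equation}
for all $(h,x)$ and $(h',x')$ in some neighborhood of $(h_0,x_0)$ in $\mathcal A'$.

If not, there are two sequences in $\mathcal A'$ converging to $(h_0,x_0)$ such that, with $\eps_j:=\norm{\pi(h_j'-h_j)}>0$,
\[
|x_j'-x_j|=o(\eps_j),\qquad(h_j'-h_j)/\eps_j\to\eta\in E\setminus\{0\}.
\]
By Lemma \ref{l:derivative} and the interior Lipschitz bound,
\[
\eps_j^{-1}d\big(u_{h_j}(x_j+\cdot),u_{h_j'}(x_j'+\cdot)\big)\to|w_\eta(x_0+\cdot)|\qquad\text{in }L^2(B_{4r_0}).
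\]
Passing to the limit in Lemma \ref{l:cone condition} at radius $t$ contradicts Lemma \ref{l:slow}. This proves \eqref{e:lipschitz}.

Since $X$ is separable, countably many such neighborhoods cover $\mathcal A$. Let $\mathcal K$ be the closure of one of them. Then \eqref{e:lipschitz} holds on $\mathcal K$. The fibers $\mathcal K_h:=\{x:(h,x)\in\mathcal K\}$ are compact and depend upper semicontinuously on $h$. For fixed $h\in X$, \eqref{e:lipschitz} says that
\[
\{(x,\eta)\in\Omega\times E:x\in\mathcal K_{h+\eta}\}
\]
is the graph of a Lipschitz map from a subset of $\R^n$ to $E\cong\R^m$. The level sets of this map are the fibers $\mathcal K_{h+\eta}$.

If $m>n$, its image is Lebesgue null, so the closed set $\{h:\mathcal K_h\ne\emptyset\}$ is thin. If $m\le n$, the coarea formula gives $\mathcal H^{n-m}(\mathcal K_{h+\eta})<\infty$ for almost every $\eta\in E$. Hausdorff content is upper semicontinuous on compact sets. So the sets
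\[
\{h\in X:\mathcal H_\infty^{n-m+1/i}(\mathcal K_h)\ge1/i'\},\qquad i,i'\in\mathbb N,
\]
are closed, and hence thin. Outside their union, $\dim_{\mathcal H}\mathcal K_h\le n-m$. Taking the union over all $\mathcal K$ and all $m$ proves Theorem \ref{t:index}. \qed

\section{Proof of Theorem \ref{t:main}}\label{s:main}

Let $h$ satisfy the conclusion of Theorem \ref{t:index}. Let $\mathcal Q$ be the set of points at which the blow-up of $u_h$ is unique and is a quadruple cone. Such a cone has index at least $3$ by Lemma \ref{l:courant}, so $\dim_{\mathcal H}\mathcal Q\le n-3$.

Put $\mathcal E:=\F(u_h)\setminus(\mathcal W\cup\mathcal Y\cup\mathcal Q)$. By Proposition \ref{p:unique}, outside a set of dimension at most $n-4$, each point of $\mathcal E$ has a unique blow-up $U$, and $U$ is the cylinder over a multiple of a cone $U_0$ in $\R^3$. The cone $U_0$ has degree greater than $3/2$ and is not a quadruple cone. So $\ind(U_0)\ge4$ by Proposition \ref{p:classification}. Jacobi fields on $U_0$ are also Jacobi fields on $U$, and hence $\ind(U)\ge4$. Theorem \ref{t:index} now gives $\dim_{\mathcal H}\mathcal E\le n-4$. \qed

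\begin{proof}[Proof of Corollary \ref{c:gibbs}]
By Lemma \ref{l:clean}, a phase which is absent from a blow-up at $x$ is absent from a neighborhood of $x$. So at most two, three and four phases meet at points of $\mathcal W$, $\mathcal Y$ and $\mathcal Q$, respectively. The claim follows from Theorems \ref{t:known} and \ref{t:main}.
\end{proof}

\begin{remark}\label{r:sharp}(Sharpness)
Let $3\le j\le\min\{N,n+1\}$. Let $T\subset\R^{j-1}$ be a small regular simplex centered at $0$, with barycentric coordinates $\beta_1,\dots,\beta_j$. Let $U_i$ be the positive homogeneous harmonic function on the cone $\{\beta_i>\max_{l\ne i}\beta_l\}$ with zero boundary values, with the same normalization for each $i$. By reflection across the walls, $U=(U_i)$ satisfies \eqref{e:class S}. Extend it trivially to $\R^n$, and take $\Omega=B_1$ and $g=U$.

By Lemma \ref{l:clean}, for all small $h$ and all small $y\in\R^{n+1-j}$, the closures of the first $j$ phases of $u_h$ cover $T\times\{y\}$, and the $i$-th closure misses the face $\{\beta_i=0\}$. By the Knaster--Kuratowski--Mazurkiewicz lemma, these closures have a common point in $T\times\{y\}$. So for \textit{every} small $h$, $j$ phases meet on a set of dimension at least $n+1-j$. The cases $j=4$ and $j=5$ show that neither bound in Theorem \ref{t:main} can be lowered.
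\end{remark}

\begin{thebibliography}{LMNS}

\bibitem[Alp20]{Alper} O.~Alper, \emph{On the singular set of free interface in an optimal partition problem}, Comm. Pure Appl. Math. \textbf{73} (2020).

\bibitem[CL07]{CL07} L.~Caffarelli and F.-H.~Lin, \emph{An optimal partition problem for eigenvalues}, J. Sci. Comput. \textbf{31} (2007).

\bibitem[CL08]{CL08} L.~Caffarelli and F.-H.~Lin, \emph{Singularly perturbed elliptic systems and multi-valued harmonic functions with free boundaries}, J. Amer. Math. Soc. \textbf{21} (2008).

\bibitem[CTV05]{CTV05} M.~Conti, S.~Terracini, and G.~Verzini, \emph{A variational problem for the spatial segregation of reaction-diffusion systems}, Indiana Univ. Math. J. \textbf{54} (2005).

\bibitem[Dee22]{Dees} B.~Dees, \emph{Rectifiability of the singular set of harmonic maps into buildings}, J. Geom. Anal. \textbf{32} (2022).

\bibitem[DM94]{DM94} L.~van den Dries and C.~Miller, \emph{On the real exponential field with restricted analytic functions}, Israel J. Math. \textbf{85} (1994).

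\bibitem[DM96]{DM96} L.~van den Dries and C.~Miller, \emph{Geometric categories and o-minimal structures}, Duke Math. J. \textbf{84} (1996).

\bibitem[FRS20]{FRS} A.~Figalli, X.~Ros-Oton, and J.~Serra, \emph{Generic regularity of free boundaries for the obstacle problem}, Publ. Math. IH\'ES \textbf{132} (2020).

\bibitem[Gen26]{MS} \emph{Generic regularity of $\mathbb Z/2$ harmonic one-forms at the Morgan--Shalen boundary}, preprint, arXiv:2612.46148.

\bibitem[GS92]{GS92} M.~Gromov and R.~Schoen, \emph{Harmonic maps into singular spaces and $p$-adic superrigidity for lattices in groups of rank one}, Publ. Math. IH\'ES \textbf{76} (1992).

\bibitem[HHT10]{HHT} B.~Helffer, T.~Hoffmann-Ostenhof, and S.~Terracini, \emph{On spectral minimal partitions: the case of the sphere}, Around the research of Vladimir Maz'ya III, Springer, 2010.

\bibitem[KS93]{KS93} N.~Korevaar and R.~Schoen, \emph{Sobolev spaces and harmonic maps for metric space targets}, Comm. Anal. Geom. \textbf{1} (1993).

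\bibitem[Kur98]{Kurdyka} K.~Kurdyka, \emph{On gradients of functions definable in o-minimal structures}, Ann. Inst. Fourier \textbf{48} (1998).

\bibitem[LMNS]{LMNS} F.~Lanzara, E.~Montefusco, V.~Nesi, and E.~Spadaro, \emph{Generic configurations in 2D strongly competing systems}, preprint.

\bibitem[LW25]{LiWang} Y.~Li and Z.~Wang, \emph{Minimal hypersurfaces for generic metrics in dimension 8}, Invent. Math. \textbf{240} (2025).

\bibitem[OV24]{OV} R.~Ognibene and B.~Velichkov, \emph{Structure of the free interfaces near triple junction singularities in harmonic maps and optimal partition problems}, arXiv:2412.00781.

\bibitem[OV25]{OVsurvey} R.~Ognibene and B.~Velichkov, \emph{A survey on the optimal partition problem}, arXiv:2510.08241.

\bibitem[Reg26]{Tjunction} \emph{Regularity of $T$-junctions in the optimal partition problem}, preprint, arXiv:2612.13914.

\bibitem[Sim83]{Simon83} L.~Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. \textbf{118} (1983).

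\bibitem[Sim95]{Simon95} L.~Simon, \emph{Rectifiability of the singular set of energy minimizing maps}, Calc. Var. Partial Differential Equations \textbf{3} (1995).

\bibitem[Sim96]{SimonBook} L.~Simon, \emph{Theorems on regularity and singularity of energy minimizing maps}, Birkh\"auser, 1996.

\bibitem[ST15]{ST15} N.~Soave and S.~Terracini, \emph{Liouville theorems and 1-dimensional symmetry for solutions of an elliptic system modelling phase separation}, Adv. Math. \textbf{279} (2015).

\bibitem[Sun03]{Sun} X.~Sun, \emph{Regularity of harmonic maps to trees}, Amer. J. Math. \textbf{125} (2003).

\bibitem[Tay76]{Taylor} J.~Taylor, \emph{The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces}, Ann. of Math. \textbf{103} (1976).

\bibitem[TT12]{TT12} H.~Tavares and S.~Terracini, \emph{Regularity of the nodal set of segregated critical configurations under a weak reflection law}, Calc. Var. Partial Differential Equations \textbf{45} (2012).

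\bibitem[TW24]{TW} C.~H.~Taubes and Y.~Wu, \emph{Topological aspects of $\mathbb Z/2\mathbb Z$ eigenfunctions for the Laplacian on $S^2$}, J. Differential Geom. \textbf{128} (2024).

\bibitem[WZ10]{WZ10} K.~Wang and Z.~Zhang, \emph{Some new results in competing systems with many species}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{27} (2010).

\end{thebibliography}

\end{document}
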